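\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{No Eigenvalues Outside the Low-Degree Spectrum of\\ Large Dimensional Nonlinear Gaussian Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y=Y(g)$ be an $N\times N$ Hermitian matrix that is a locally Lipschitz function of a standard Gaussian vector $g\in\R^n$. If the function is affine and a covariance parameter $v$ is small, the spectrum of $Y$ is known to be close to that of a nonrandom operator. This is called intrinsic freeness. For nonlinear functions, the known general inequalities lose a constant or a logarithmic factor in the norm, and do not locate spectral gaps. We prove a sharp theorem for the nonlinear case. If $v\log^{3/2}(2Nn)$ is small, then the edges and gaps of the spectrum are determined by the action of $Y$ on vector-valued polynomials in $g$, of a degree that depends only on the required accuracy. No independence of entries, symmetry or algebraic structure is assumed. As consequences, we obtain the norm of a Gaussian matrix chaos up to a factor $1+o(1)$, and we show that, under a mild symmetry, no eigenvalues appear outside the support of the limiting spectral distribution.
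\end{abstract}

\section{Introduction}

Let $g=(g_1,\dots,g_n)$ be a vector of independent standard real Gaussian variables, and let $Y=Y(g)$ be an $N\times N$ Hermitian matrix whose entries are functions of $g$. Examples are Gaussian information-plus-noise matrices, kernel matrices, polynomials in $g$ with arbitrary matrix coefficients, and solutions of convex programs with Gaussian data. Write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and put $\partial_\alpha=\partial/\partial g_\alpha$. We measure the dependence of $Y$ on $g$ by
\begin{equation}\label{par}
\sigma(Y)^2=\E\Big\|\sum_{\alpha}(\partial_\alpha Y)^2\Big\|,\qquad
\nu(Y)=\sup_{\xi\in\C^n,\,|\xi|=1}\Big\|\sum_\alpha\xi_\alpha\partial_\alpha Y\Big\|_F,\qquad
v(Y)=\big(\E\,\nu(Y)^4\big)^{1/4}.
\end{equation}
Thus $\nu(Y)$ is the local Lipschitz constant of $Y$ in the Frobenius norm. For a normalized Gaussian Wigner matrix, $\sigma\asymp1$ and $v\asymp N^{-1/2}$.

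The absence of eigenvalues outside the support of the limiting spectral distribution (LSD) was proved for sample covariance matrices in \cite{BS}, for noncentral ones in \cite{BHSZ}, and for polynomials in GUE matrices in \cite{HT}. Bandeira, Boedihardjo and van Handel \cite{BBvH} found a theorem that covers every \emph{affine} function $Y$: with high probability, its spectrum lies within $O(v^{1/2}\sigma^{1/2}\log^{3/4}N)$ of the spectrum of the operator obtained by replacing the $g_\alpha$ with free semicircular elements. The reverse inclusion is proved in \cite{BCSvH}, and sums of independent matrices are treated in \cite{BvH}. These results extend to polynomials in finitely many such matrices by linearization.

For a general nonlinear $Y$, less is known. Matrix Poincar\'e and semigroup inequalities \cite{ABY,HuT} bound $\|Y-\E Y\|$ with a loss that is logarithmic in $N$. For polynomial $Y$, Bandeira, Lucca, Nizi\'c-Nikolac and van Handel \cite{BLNvH} remove the logarithm when parameters of the type $v$ are small, and obtain the norm up to a factor depending on the degree. Sharp results exist for particular structures, such as kernel matrices \cite{FM} and certain convex matrix models \cite{GS,JNP}; see also \cite{BDM}. As far as we know, the problem of locating the edges and gaps of a general $Y$ with small $v$ has been open, even for quadratic polynomials with general coefficients.

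Two difficulties arise. There is no equation for a Stieltjes transform, and no evident way to substitute free variables into a function of commuting ones. Moreover, moments of bounded order do not suffice. For $n=N$, the matrix $gg^*/N$ has $\sigma\asymp1$, $v\asymp N^{-1/2}$ and an eigenvalue near $1$, although $\E Y^k\to0$ in norm for each $k\ge1$. Its eigenvector, however, is a polynomial of degree one in $g$. We show that polynomial vectors account for the whole spectrum in general.

Let $\cP_\ell$ be the space of $\C^N$-valued polynomials in $g$ of degree at most $\ell$, with the norm $\|\psi\|_2=(\E|\psi(g)|^2)^{1/2}$. Let $\Pi_\ell$ be the orthogonal projection of $L^2$ onto $\cP_\ell$. Regarding $Y$ as a multiplication operator, define
\begin{equation}\label{Kd}
K_\ell=\Pi_\ell Y\Pi_\ell\big|_{\cP_\ell},\qquad
d_\ell(x)=\min_{\psi\in\cP_\ell,\ \|\psi\|_2=1}\|(Y-x)\psi\|_2 .
\end{equation}
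Both are nonrandom. The matrix $K_\ell$ has order $N\binom{n+\ell}{\ell}$, and $d_\ell(x)^2$ is the least eigenvalue of the corresponding matrix for $(Y-x)^2$. Throughout, $L=\log(2Nn)$, and $C,c$ are positive absolute constants whose values may change. The main theorem is the following.

\begin{theorem}\label{main}
Assume that
\begin{enumerate}
\item[(a)] $Y$ is a locally Lipschitz function from $\R^n$ to the $N\times N$ Hermitian matrices;
\item[(b)] $v=v(Y)$ is finite.
\end{enumerate}
Put $M=\|\E Y\|+\sigma(Y)$. Then, for every integer $\ell\ge1$ and every $x\in\R$,
\begin{equation}\label{mainineq}
\big|\E\lmax(Y)-\lmax(K_\ell)\big|+\big|\E\dist(x,\spec Y)-d_\ell(x)\big|
\le C\big(M\ell^{-c}+3^\ell L^{3/2}v\big).
\end{equation}
The random variables $\lmax(Y)$ and $\dist(x,\spec Y)$ are within $Cv$ of their means in $L^4$.
\end{theorem}

The degree needed for accuracy $\varepsilon M$ is therefore a power of $1/\varepsilon$, whatever the dimension. For comparison, if $Y$ is a polynomial of degree $m$, the moment method gives $\E\operatorname{Tr}Y^{2k}\le N\|K_{mk}\|^{2k}$, which needs a degree of order $\log N$.

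For a sequence $Y_N$, with $n=n(N)$, define the \emph{low-degree spectrum} by
\[
S=\Big\{x\in\R:\ \lim_{\ell\to\infty}\liminf_{N\to\infty}d_\ell(x)=0\Big\}.
\]

\begin{corollary}\label{gap}
Assume that $\|\E Y_N\|+\sigma(Y_N)$ is bounded and that $L^{3/2}v(Y_N)\to0$. If $[a,b]\cap S=\emptyset$, then
\begin{equation}\label{noeig}
\mathbf P\big(Y_N\text{ has an eigenvalue in }[a,b]\big)\to0 .
\end{equation}
Conversely, if $x\in S$, then $\dist(x,\spec Y_N)\to0$ in probability along a subsequence. If $L^{3/2}\sup_g\nu(Y_N)\to0$, the probabilities in \eqref{noeig} are summable.
\end{corollary}

Next consider a matrix chaos of degree $m$,
\begin{equation}\label{chaos}
Y=\sum_{k=0}^m\sum_{\alpha\in[n]^k}T_\alpha\,\wick{g_\alpha}.
\end{equation}
Here $\wick{g_\alpha}$ is the Wick product of $g_{\alpha_1},\dots,g_{\alpha_k}$, and the Hermitian coefficients $T_\alpha$ are symmetric in $\alpha$. For $\alpha\in[n]^q$ and $\beta\in[n]^r$, arrange the numbers $(T_{\alpha\beta})_{ij}$ in two ways. The matrix $T^{q,r}$ has rows $(i,\alpha)$ and columns $(j,\beta)$. The matrix $\widetilde T^{q,r}$ has rows $(i,j,\alpha)$ and columns $\beta$. Put
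\[
\sigma_0=\max_{q+r\le m}\|T^{q,r}\|,\qquad v_0=\max_{q+r\le m,\ r\ge1}\|\widetilde T^{q,r}\|.
\]
These are the parameters of \cite{BLNvH}, where $\E\|Y\|\le C_m(\sigma_0+L^{(m+2)/2}v_0)$ is proved for decoupled chaoses. In the range where that bound has no logarithmic loss, we obtain the exact constant.

\begin{corollary}\label{corchaos}
Let $Y$ be given by \eqref{chaos}, with $m\ge1$ fixed.
\begin{enumerate}
\item[(i)] For $\ell\ge m$, we have $\|K_\ell\|\ge\sigma_0/C_m$ and
\[
\big|\E\|Y\|-\|K_\ell\|\big|\le C_m\big(\sigma_0\ell^{-c}+3^\ell L^{(m+2)/2}v_0\big).
\]
\item[(ii)] Suppose that only the term $k=m$ is present, that $\sigma_0$ is bounded, and that $L^{(m+2)/2}v_0\to0$. With $\kappa_q=m!\,\|T^{q,m-q}\|/\sqrt{q!(m-q)!}$,
\[
\max_{0\le q\le m}\kappa_q-o(1)\le\E\|Y\|\le\sum_{q=0}^m\kappa_q+o(1).
\]
\item[(iii)] If, in addition, $\E Y^2=I$ and $\kappa_q\to0$ for $0<q<m$, then $\|Y\|\to2$ in probability.
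\end{enumerate}
\end{corollary}

Part (ii) is an analogue, for commuting Gaussian variables, of the Haagerup--Buchholz inequality on free groups \cite{Ha,Bu}. Finally, a symmetry allows us to replace $S$ by the support of the LSD.

\begin{corollary}\label{sym}
In addition to the assumptions of Corollary \ref{gap}, assume that
\begin{enumerate}
\item[(a)] a group $\Gamma_N$ has an orthogonal representation $O$ on $\R^n$ and a unitary representation $U$ on $\C^N$, and $Y_N(O_\gamma g)=U_\gamma Y_N(g)U_\gamma^*$;
\item[(b)] for each $k\ge0$ there is $\rho_k>0$ such that, for all large $N$, every nonzero invariant subspace of $\C^N\otimes(\C^n)^{\otimes k}$ has dimension at least $\rho_kN$;
\item[(c)] the empirical spectral distribution of $Y_N$ converges weakly in probability to a nonrandom $\mu$.
\end{enumerate}
Then $S=\operatorname{supp}\mu$. In particular, \eqref{noeig} holds for every $[a,b]$ outside the support of $\mu$.
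\end{corollary}

\begin{remark}\label{remlip}
Suppose that the nonzero entries of $Y$ lie in a fixed pattern with at most $w$ positions per row, and that $Y$ is $A/\sqrt w$-Lipschitz in the Frobenius norm. Then $v\le A/\sqrt w$. Also $\sigma\le A$, because $\sum_\alpha|(\partial_\alpha Yu)_i|^2\le\nu(Y)^2\sum_{j\sim i}|u_j|^2$ for every vector $u$, where $j\sim i$ refers to the pattern. So the results apply when $A$ and $\|\E Y\|$ are bounded and $w/L^3\to\infty$. Singular values of rectangular matrices are covered by Hermitian dilation.
\end{remark}

\begin{remark}
A small finite group suffices in Corollary \ref{sym}. Let $g$ list the entries of a real symmetric matrix supported on a vertex-transitive graph. Let $\Gamma_N$ be generated by the diagonal sign matrices and the graph automorphisms, acting by conjugation. The characters of the sign group that occur in $\C^N\otimes(\C^n)^{\otimes k}$ correspond to subsets of $[N]$ of odd size at most $2k+1$. The translates of such a subset cover $[N]$, so (b) holds with $\rho_k=1/(2k+1)$. Condition (a) is preserved by products, functional calculus, restriction to the edges, odd entrywise functions, and projections onto invariant closed convex sets.
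\end{remark}

\begin{remark}
Some power of $L$ is necessary. The matrix $Y=\operatorname{diag}(g_1,\dots,g_N)/\sqrt{\log N}$ has $\sigma=v=(\log N)^{-1/2}$ and $\lmax(Y)\to\sqrt2$, while $\|K_\ell\|\to0$ for fixed $\ell$. Our exponent $3/2$ is inherited from \cite{BBvH}. The rate in \eqref{mainineq} is not claimed to be optimal: optimizing over $\ell$ gives only a negative power of $\log(M/(L^{3/2}v))$. For affine $Y$, the rates of \cite{BBvH,BCSvH} are much better.
\end{remark}

The plan of the proof resembles that of \cite{BHSZ} and its predecessor \cite{BS}. There, a test function is built that is of order one at a supposed outlier and, being a product of many factors, is very small on the support. The resulting statistic is split into a random and a nonrandom part, and each is shown to be too small to allow a single eigenvalue. Since we have no limiting equation, we do not take the trace of the test function, but keep it as a matrix $F$. Its nonrandom part consists of its Hermite coefficients of low order, which $K_\ell$ controls. The main new estimate, Proposition \ref{random}, shows that if these coefficients are small then $F$ is small in spectral norm.

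Several ingredients are borrowed. We use the rotation argument of Maurey and Pisier \cite{Pi86} and the inequality of \cite{BBvH}, the latter only up to a constant factor. Iterating a Khintchine inequality over rearranged coefficient tensors is an idea of Haagerup and Pisier \cite{HP}, developed in \cite{BLNvH}. Step 2 in Section 3 is an approximate version of the analyticity arguments of Kato \cite{Ka} and Pisier \cite{Pi82}. The use of multiplicities in Corollary \ref{sym} follows Sarnak and Xue \cite{SX}. Matrices like $K_\ell$ appear as Kikuchi matrices and their bosonic versions \cite{WAM,Has}. See \cite{BKNPW} for limit theorems on Kikuchi matrices, and \cite{Zh} for low-degree approximation of eigenvectors of random matrices.

Section 2 reduces the problem to bounded matrices. The random and nonrandom parts are estimated in Sections 3 and 4. Section 5 finishes the proofs, and Section 6 lists the results that we quote.

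\section{Preliminary Results}

For a rectangular matrix function $B(g)$, put
\[
[B]=(\E\|B\|^2)^{1/2},\qquad \|B\|_{(\ell)}=\|\Pi_\ell B\Pi_\ell\|,
\]
where $\Pi_\ell$ acts on vector-valued functions of the appropriate dimension. For $\alpha\in[n]^k$, write $\partial_\alpha=\partial_{\alpha_1}\cdots\partial_{\alpha_k}$. Let $\nabla^{q,r}B$ be the block matrix $(\partial_\alpha\partial_\beta B)_{\alpha\in[n]^q,\beta\in[n]^r}$. Define $\nu(B)$ and $v(B)$ as in \eqref{par}, and
\[
\sigma(B)^2=\E\max\big\{\|\nabla^{1,0}B\|^2,\|\nabla^{0,1}B\|^2\big\}.
\]
This agrees with \eqref{par} for Hermitian $B$.

Let $h$ be an independent copy of $g$. The Ornstein--Uhlenbeck semigroup is
\[
P_tB(x)=\E B\big(e^{-t}x+\sqrt{1-e^{-2t}}\,h\big),\qquad P_\infty B=\E B.
\]
Since $\partial_\alpha P_t=e^{-t}P_t\partial_\alpha$ for $\alpha\in[n]$, Jensen's inequality shows that $P_t$ does not increase $[\,\cdot\,]$, $\sigma$ or $v$.

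The functions considered below belong to the Gaussian Sobolev space $W^{1,4}$, so by density we may compute as if they were smooth. For $\alpha\in[n]^k$, the symbol $\E\partial_\alpha B$ means $\E(B\,\wick{g_\alpha})$. This is its usual value when $B$ is smooth.

\begin{lemma}\label{rot}
There is an absolute constant $C_0\ge1$ such that, for $B$ of size $N_1\times N_2$ and $0<t\le\infty$,
\[
[B-P_tB]\le C_0\min(1,\sqrt t)\big(\sigma(B)+v(B)\log^{3/2}(N_1+N_2)\big).
\]
\end{lemma}

\begin{proof}
Let $g_u=g\cos u+h\sin u$ and $h_u=-g\sin u+h\cos u$. These are independent standard Gaussian vectors. Choose $u_0\in(0,\pi/2]$ with $\cos u_0=e^{-t}$. Then
\begin{equation}\label{rotid}
P_tB(g)-B(g)=\E_h\int_0^{u_0}\sum_\alpha(h_u)_\alpha\,\partial_\alpha B(g_u)\,du .
\end{equation}
Apply the inequalities of Jensen and Minkowski, and then Lemma \ref{nck} conditionally on $g_u$. Finally, $u_0\le\frac\pi2\min(1,\sqrt{2t})$.
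\end{proof}

One half of Theorem \ref{main} follows from concentration. Let $Z=\Phi(Y)$, where $\Phi$ is real-valued and $1$-Lipschitz for the spectral norm. Then $|\nabla Z|\le\nu(Y)$. By Lemma \ref{gauss}(i),(ii) and H\"older's inequality, every unit vector $\psi\in\cP_\ell$ satisfies
\begin{equation}\label{conc}
\|Z-\E Z\|_4\le Cv,\qquad \|(Z-\E Z)\psi\|_2\le C3^{\ell/2}v .
\end{equation}
This proves the last assertion of the theorem. Pointwise, $\psi^*Y\psi\le\lmax(Y)|\psi|^2$ and $|(Y-x)\psi|\ge\dist(x,\spec Y)|\psi|$. Hence
\begin{equation}\label{easy}
\lmax(K_\ell)\le\E\lmax(Y)+C3^{\ell/2}v,\qquad
d_\ell(x)\ge\E\dist(x,\spec Y)-C3^{\ell/2}v .
\end{equation}

For the opposite inequalities we first truncate. If $M=0$ then $Y=0$, so by scaling we may take $M=1$. Lemma \ref{rot} gives $\E\|Y\|\le C(1+L^{3/2}v)$.

Suppose that $L^{3/2}v>1$. By \eqref{conc} with $Z=\|Y\|$, both $\E\|Y\|$ and $\|Y\Pi_\ell\|$ are at most $C3^\ell L^{3/2}v$. So the first two quantities compared in \eqref{mainineq} are within this distance of $0$, and the other two are within this distance of $|x|$. The theorem follows in this case.

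We may therefore assume that $L^{3/2}v\le1$, so that $\E\|Y\|\le R$ for an absolute constant $R$. Fix a function $\varphi$ with $\varphi'\in C_c^\infty$, $0\le\varphi'\le1$, $|\varphi|\le2R$, and $\varphi(y)=y$ on $[-R,R]$. Then
\[
\|Y-\varphi(Y)\|\le(\|Y\|-R)_+\le\big|\|Y\|-\E\|Y\|\big|.
\]
By \eqref{conc}, replacing $Y$ by $\varphi(Y)$ changes each of the four quantities in \eqref{mainineq} by at most $C3^{\ell/2}v$. By Lemma \ref{calc}, it multiplies $\sigma$ and $v$ by at most $C$. It is thus enough to prove \eqref{mainineq}, with $M$ replaced by $1$, when
\begin{equation}\label{trunc}
\|Y\|\le2R\ \text{ everywhere},\qquad \sigma(Y)\le C .
\end{equation}
This case will be deduced from the next theorem, whose proof occupies Sections 3--5.

\begin{theorem}\label{core}
Let $W(g)$ be locally Lipschitz and Hermitian of order $N$, with $0\le W\le I$ and $\sigma(W)\le1$. Then, for every $\ell\ge1$,
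\[
\E\|W\|\le\|W\|_{(\ell)}+C\ell^{-c}+e^\ell L^{3/2}v(W).
\]
\end{theorem}

We need two more lemmas.

\begin{lemma}\label{coef}
If $k=q+r$, then $\|\E\nabla^{q,r}B\|\le2^k\sqrt{k!}\,\|B\|_{(k)}$.
\end{lemma}

\begin{proof}
Let $\partial_\alpha^*=g_\alpha-\partial_\alpha$. For polynomials $\psi,\phi_1,\dots,\phi_n$ of degree at most $j$, integration by parts gives the identity of $L^2$ inner products
\[
\sum_\alpha\langle\phi_\alpha,(\partial_\alpha B)\psi\rangle
=\Big\langle\sum_\alpha\partial_\alpha^*\phi_\alpha,B\psi\Big\rangle-\sum_\alpha\langle\phi_\alpha,B\,\partial_\alpha\psi\rangle .
\]
By Lemma \ref{gauss}(iii), $\|\nabla^{1,0}B\|_{(j)}\le2\sqrt{j+1}\,\|B\|_{(j+1)}$. Taking adjoints gives the same bound for $\nabla^{0,1}B$. Start from $\|\E\nabla^{q,r}B\|=\|\nabla^{q,r}B\|_{(0)}$ and apply these bounds with $j=0,\dots,k-1$.
\end{proof}

\begin{lemma}\label{smooth}
Let $c_t=(e^{2t}-1)^{-1/2}$ and $k=q+r$. Then
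\begin{align}
\sigma(P_tB)&\le c_t[B]\le(2t)^{-1/2}[B],\label{s1}\\
v(\nabla^{q,r}P_tB)&\le c_t^k\sqrt{k!}\,v(B),\label{s2}\\
\sup_g\|\nabla^{q,r}P_tB\|&\le(2c_t)^k\sqrt{k!}\,\sup_g\|B\|.\label{s3}
\end{align}
\end{lemma}

\begin{proof}
For a function $u$, put $u_x(h)=u(e^{-t}x+\sqrt{1-e^{-2t}}\,h)$. For $\alpha\in[n]^k$ we have $\partial_\alpha P_tu(x)=c_t^k\,\E\partial_\alpha u_x$. Lemma \ref{coef}, applied to $B_x$, gives \eqref{s3}. If $u$ takes values in a Hilbert space, Lemma \ref{gauss}(iv) gives, pointwise,
\[
\sum_{\alpha\in[n]^k}|\partial_\alpha P_tu|^2\le k!\,c_t^{2k}P_t|u|^2 .
\]
With $k=1$ and $u=By$ or $u=B^*y$ for unit vectors $y$, this bounds both $\|\nabla^{1,0}P_tB\|^2$ and $\|\nabla^{0,1}P_tB\|^2$ by $c_t^2P_t\|B\|^2$. This proves \eqref{s1}. With $u=\sum_\beta\xi_\beta\partial_\beta B$ and the Frobenius norm, it gives $\nu(\nabla^{q,r}P_tB)^2\le k!\,c_t^{2k}P_t(\nu(B)^2)$. Squaring and integrating proves \eqref{s2}.
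\end{proof}

\section{Estimate of the Random Part}

We show here that a bounded matrix function with small $v$ is small if its first Hermite coefficients are small.

\begin{proposition}\label{random}
There is an absolute constant $\theta>0$ with the following property. Let $F(g)$ be locally Lipschitz and Hermitian of order $N$, with $\|F\|\le1$ everywhere. Suppose that, for an integer $J\ge1$,
\begin{equation}\label{hyp}
L^{3/2}v(F)\le e^{-J},\qquad
\|\E\nabla^{q,r}F\|\le2^k\sqrt{k!}\,e^{-J}\quad\text{for all }k=q+r\le J .
\end{equation}
Then $[F]\le C(1+\sigma(F))J^{-\theta}$.
\end{proposition}

\begin{proof}
We first bound $P_TF$ at a large time $T$, and then carry the bound back to a time near zero.

\medskip\noindent\emph{Step 1: a large time.}
Let $A=4eC_0$ and $T=\frac12\log(1+A^2J)\ge1$. Then $c_T=1/(A\sqrt J)$, and so
\[
(2c_T)^k\sqrt{k!}\le(2/A)^k\qquad(0\le k\le J).
\]
Put $U_k=\max_{q+r=k}[\nabla^{q,r}P_TF]$. By \eqref{s3}, $U_J\le(2/A)^J$.

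Let $k=q+r<J$ and $B=\nabla^{q,r}P_TF$. We have $\E B=e^{-kT}\E\nabla^{q,r}F$, where $e^{-T}\le c_T$, and $\sigma(B)\le2U_{k+1}$. The logarithm of the sum of the two dimensions of $B$ is at most $(k+1)L$. Lemma \ref{rot} with $t=\infty$, together with \eqref{s2} and \eqref{hyp}, yields
\[
U_k\le(2/A)^k\big(1+C_0(k+1)^{3/2}\big)e^{-J}+2C_0U_{k+1}.
\]
Since $4C_0/A=e^{-1}$, iteration gives
\begin{equation}\label{largeT}
[P_TF]=U_0\le e^{-J}\sum_{k\ge0}e^{-k}\big(1+C_0(k+1)^{3/2}\big)+e^{-J}\le Ce^{-J}.
\end{equation}

\medskip\noindent\emph{Step 2: differences in time.}
Fix an absolute constant $K\ge1$ with $C_0(2K)^{-1/2}\le1/32$. For $\tau>0$, let $Q_\tau=(I-P_\tau)P_{K\tau}$. Lemma \ref{rot} and \eqref{s1} show that, for $B$ of order $N$,
\[
[Q_\tau B]\le\tfrac1{32}[B]+C_0L^{3/2}v(B),\qquad v(Q_\tau B)\le2v(B).
\]
It follows by induction that
\begin{equation}\label{diff}
[Q_\tau^kF]\le32^{-k}+C_02^ke^{-J}\qquad(k\ge1).
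\end{equation}

Expand $1=(z+(1-z))^{2k-1}$ by the binomial theorem. Each term is divisible by $z^k$ or by $(1-z)^k$, and in either case the quotient contains at most $k-1$ factors $1-z$. Hence
\[
1=z^kp_1(z)+(1-z)^kp_2(z),
\]
where the absolute values of the coefficients of each polynomial $p_i$ sum to at most $2^{2k-1}2^{k-1}\le8^k$. Given $t>0$, take $\tau=t/(Kk)$ and $t'=(1+1/K)t$. Substituting $z=P_\tau$ and applying the identity to $P_tF$, we get
\begin{equation}\label{bezout}
P_tF=p_1(P_\tau)P_{t'}F+p_2(P_\tau)Q_\tau^kF .
\end{equation}

Put $\omega(t)=[P_tF]+e^{-J}$. This function is nonincreasing, with values in $(0,2]$. By \eqref{diff} and \eqref{bezout},
\[
\omega(t)\le8^k\omega(t')+4^{-k}+C_016^ke^{-J}\le2C_016^k\omega(t')+4^{-k}.
\]
The last bound also holds for $k=0$, because $[P_tF]\le1$. If $\omega(t')\le1$, choose $k\ge0$ with $64^{-k-1}<\omega(t')\le64^{-k}$. We obtain
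\begin{equation}\label{third}
\omega(t)\le(2C_0+4)\,\omega\big((1+1/K)t\big)^{1/3}.
\end{equation}
If $\omega(t')>1$, then \eqref{third} holds because $\omega\le2$.

\medskip\noindent\emph{Step 3: return to time zero.}
Let $D=\log3/\log(1+1/K)$ and $t=J^{-1/(4D)}\le T$. Let $j\ge0$ be the least integer with $(1+1/K)^jt\ge T$. Then
\[
3^{-j}J\ge\tfrac13J(t/T)^D=\tfrac13J^{3/4}T^{-D}\ge c\sqrt J,
\]
since $T\le C\log(2J)$. Applying \eqref{third} $j$ times and using \eqref{largeT}, we find
\[
[P_tF]\le(2C_0+4)^{3/2}\,\omega(T)^{3^{-j}}\le Ce^{-c\sqrt J}.
\]
By Lemma \ref{rot}, $[F-P_tF]\le C_0\sqrt t\,(\sigma(F)+1)$. The proposition follows, with $\theta=1/(8D)$.
\end{proof}

\section{Estimate of the Nonrandom Part}

We now construct a test matrix whose first Hermite coefficients are small. In this section $0\le W\le I$ and $0<\delta\le1/2$. Put
\[
\widetilde W=P_{\delta^2}W,\qquad p=1-e^{-2\delta^2}\ge\delta^2 .
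\]
Note that $0\le\widetilde W\le I$. Smoothing does not increase the low-degree norm, and it limits the amount by which multiplication can raise the degree.

\begin{lemma}\label{leak}
For all integers $\ell,m,\Delta\ge1$,
\[
\|\widetilde W\|_{(\ell)}\le\|W\|_{(\ell)},\qquad
\|(I-\Pi_{m+\Delta})\widetilde W\Pi_m\|\le2\exp\Big(-\frac{p^2\Delta^2}{4(m+\Delta)}\Big).
\]
\end{lemma}

\begin{proof}
Let $X=\sqrt{1-p}\,g+\sqrt p\,h$, and define the isometry $V\psi(g,h)=\psi(X)$. Since $\E(W(g)\mid X)=\widetilde W(X)$,
\begin{equation}\label{dil}
\langle\phi,\widetilde W\psi\rangle=\langle V\phi,W(g)V\psi\rangle .
\end{equation}
If $\psi\in\cP_\ell$, then $V\psi(\cdot,h)\in\cP_\ell$ for every $h$. Taking $\phi=\psi$ and integrating first in $g$ proves the first assertion.

For the second, let $\psi\in\cP_m$ and $\phi\perp\cP_{m+\Delta}$ be unit vectors. Let $\Pi'$ be the projection onto functions whose Hermite degree in $h$ is at most $u=p(m+\Delta/2)$. It commutes with multiplication by $W(g)$. So \eqref{dil} gives
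\[
|\langle\phi,\widetilde W\psi\rangle|\le\|\Pi'V\phi\|_2+\|(I-\Pi')V\psi\|_2 .
\]
Both $V$ and $\Pi'$ preserve the total Hermite degree. By Lemma \ref{gauss}(v) and the monotonicity of the binomial law in its number of trials,
\[
\|\Pi'V\phi\|_2^2\le\mathbf P\big(\mathrm{Bin}(m+\Delta,p)\le u\big),\qquad
\|(I-\Pi')V\psi\|_2^2\le\mathbf P\big(\mathrm{Bin}(m,p)>u\big).
\]
In both cases $u$ is at distance $p\Delta/2$ from the mean. By Hoeffding's inequality, each probability is at most $\exp(-p^2\Delta^2/(2(m+\Delta)))$.
\end{proof}

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{proposition}\label{nonrandom}
For an integer $J\ge1$, let $k=\lceil4J/\delta\rceil$ and $\Delta=\lceil16k^2\delta^{-5}\rceil$. Let $\ell\ge(k+1)\Delta$, and put
\[
\lambda=\|W\|_{(\ell)},\qquad F=\chi\big((\widetilde W-\lambda-\delta)/\delta\big).
\]
Then $\|F\|_{(J)}\le e^{-J}$. In particular, $F$ satisfies the second condition in \eqref{hyp}.
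\end{proposition}

\begin{proof}
Let $\psi_0\in\cP_J\subset\cP_\Delta$ be a unit vector, and define $\psi_i=\Pi_{(i+1)\Delta}\widetilde W\psi_{i-1}$ for $1\le i\le k$. All these vectors belong to $\cP_\ell$, and $\lambda\le1$. By Lemma \ref{leak},
\[
\|\psi_i\|_2\le\lambda^i,\qquad
\|\widetilde W\psi_{i-1}-\psi_i\|_2\le2\exp\Big(-\frac{\delta^4\Delta}{4(k+1)}\Big)\le2e^{-2k/\delta}.
\]
As $\widetilde W$ is a contraction, $\|\widetilde W^k\psi_0\|_2\le\lambda^k+2ke^{-2k/\delta}$.

For $y\ge0$ we have $\chi((y-\lambda-\delta)/\delta)\le(y/(\lambda+\delta))^k$. The spectral theorem therefore gives
\[
\|F\psi_0\|_2\le(\lambda+\delta)^{-k}\|\widetilde W^k\psi_0\|_2\le(1+\delta)^{-k}+2k\delta^{-k}e^{-2k/\delta}.
\]
The first term is at most $e^{-k\delta/2}\le e^{-2J}$. The second is at most $e^{k-k/\delta}\le e^{-k}\le e^{-2J}$. Hence $\|F\psi_0\|_2\le2e^{-2J}\le e^{-J}$. The last assertion follows from Lemma \ref{coef}.
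\end{proof}

\section{Completing the Proofs}

\begin{proof}[Proof of Theorem \ref{core}]
Since $\|W\|\le1$, we may assume that $L^{3/2}v(W)\le e^{-\ell}$ and that $\ell$ exceeds any given absolute constant. For $0<\delta\le1/2$, take $J=\lceil\delta^{-2/\theta}\rceil$, and let $k,\Delta$ be as in Proposition \ref{nonrandom}. Then $(k+1)\Delta\le\delta^{-C_1}$ for an absolute constant $C_1$. Choose $\delta=\ell^{-1/C_1}$, so that the proposition applies, and let $\lambda$ and $F$ be as defined there.

By Lemma \ref{calc}, $\sigma(F)\le C/\delta$ and $L^{3/2}v(F)\le C\delta^{-1}e^{-\ell}$. The latter is at most $e^{-J}$, because $\ell\ge J+\delta^{-5}$ and $\delta$ is small. Thus \eqref{hyp} holds, and Proposition \ref{random} gives
\[
[F]\le C\delta^{-1}J^{-\theta}\le C\delta .
\]
If $\widetilde W$ has even one eigenvalue above $\lambda+2\delta$, then $\|F\|=1$. This event has probability at most $C\delta^2$, and so $\E\|\widetilde W\|\le\lambda+C\delta$. Finally, $[W-\widetilde W]\le2C_0\delta$ by Lemma \ref{rot}. Hence $\E\|W\|\le\lambda+C\delta$.
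\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove the inequalities opposite to \eqref{easy}, under \eqref{trunc}. Let $C_2$ be a large absolute constant. Theorem \ref{core} applies to $W=(Y+2R)/C_2$ and gives
\[
\E\lmax(Y)\le\lmax(K_\ell)+C\big(\ell^{-c}+e^\ell L^{3/2}v\big).
\]

For $|x|\le2R$, take $W=(16R^2-(Y-x)^2)/C_2$. Then $0\le W\le I$, and the product rule gives $\sigma(W)\le1$ and $v(W)\le Cv$. With $Z=\dist(x,\spec Y)$,
\[
C_2\|W\|=16R^2-Z^2,\qquad C_2\|W\|_{(\ell)}=16R^2-d_\ell(x)^2 .
\]
Hence $d_\ell(x)^2\le\E Z^2+C(\ell^{-c}+e^\ell L^{3/2}v)$. Now take square roots, and use
\[
(\E Z^2)^{1/2}\le\E Z+Cv,\qquad (e^\ell L^{3/2}v)^{1/2}\le(e/3)^\ell+3^\ell L^{3/2}v .
\]
This gives the required upper bound for $d_\ell(x)$, with a smaller $c$.

For $x>2R$, we have $d_\ell(x)\le d_\ell(2R)+x-2R$, while $\dist(x,\spec Y)=\dist(2R,\spec Y)+x-2R$. So the bound extends to these $x$, and likewise to $x<-2R$.
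\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Put $Z_N(x)=\dist(x,\spec Y_N)$. By Theorem \ref{main},
\[
\lim_{\ell\to\infty}\liminf_{N\to\infty}d_\ell(x)=\liminf_{N\to\infty}\E Z_N(x).
\]
This proves the converse assertion. The right side is $1$-Lipschitz in $x$. If $[a,b]\cap S=\emptyset$, it is therefore at least $3\eta$ on $[a,b]$, for some $\eta>0$.

Take a finite $\eta$-net of $[a,b]$. An eigenvalue in $[a,b]$ forces $Z_N(x)\le\eta$ at a point $x$ of the net. For large $N$ this implies $Z_N(x)\le\E Z_N(x)-\eta$, which by \eqref{conc} has probability at most $C(v/\eta)^4$. If $\bar\nu=\sup_g\nu(Y_N)$ is finite, Lemma \ref{gauss}(i) gives the bound $\exp(-\eta^2/(2\bar\nu^2))$ instead. This is summable when $L^{3/2}\bar\nu\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corchaos}]
(i) We have $\E\nabla^{q,r}Y=(q+r)!\,T^{q,r}$, so the lower bound for $\|K_\ell\|$ follows from Lemma \ref{coef}.

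To estimate $v$, combine \eqref{rotid} with the second inequality of Lemma \ref{nck}. For an $N_1\times N_2$ matrix polynomial $B$, this gives
\[
(\E\|B\|^4)^{1/4}\le\|\E B\|+C\log^{1/2}(N_1+N_2)\max_{q+r=1}\big(\E\|\nabla^{q,r}B\|^4\big)^{1/4}.
\]
For $j=q+r<m$, the variable $\nu(\nabla^{q,r}Y)$ is the norm of an $N^2n^j\times n$ matrix polynomial $B$ of degree at most $m-1$. Each nonzero $\E\nabla^{q',r'}B$ equals $(j+1+q'+r')!\,\widetilde T^{j+q',1+r'}$, up to the order of rows and columns. Iterating the last inequality at most $m-1$ times, we obtain
\[
v(\nabla^{q,r}Y)\le C_mL^{(m-1)/2}v_0 .
\]
Put $U_j=\max_{q+r=j}[\nabla^{q,r}Y]$. Then $U_m\le m!\,\sigma_0$, and Lemma \ref{rot} gives $U_j\le C_m(\sigma_0+U_{j+1}+L^{(m+2)/2}v_0)$. Hence $\sigma(Y)=U_1\le C_m(\sigma_0+L^{(m+2)/2}v_0)$. Now apply Theorem \ref{main} to $Y$ and $-Y$. By \eqref{conc}, $\E\|Y\|$ differs from $\max_\pm\E\lmax(\pm Y)$ by at most $Cv$, and (i) follows.

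\medskip
(ii) Multiplication by a Wick product is the normally ordered product of the operators $\partial^*_{\alpha_i}+\partial_{\alpha_i}$. Therefore
\[
Y=\sum_{q+r=m}\binom mqB_{q,r},\qquad
B_{q,r}=\sum_{\alpha\in[n]^q,\ \beta\in[n]^r}T_{\alpha\beta}\,\partial_\alpha^*\partial_\beta .
\]
Only $B_{q,r}$ contributes to the block of $Y$ from Hermite degree $r$ to degree $q$. This block has norm $\binom mq\sqrt{q!r!}\,\|T^{q,r}\|=\kappa_q$. Together with \eqref{easy}, this proves the lower bound.

By (i), the upper bound follows if we show that, for each fixed $\ell$,
\begin{equation}\label{Bqr}
\|B_{q,r}\Pi_\ell\|\le\sqrt{q!r!}\,\|T^{q,r}\|+C_{m,\ell}\,v_0 .
\end{equation}
For $\alpha\in[n]^q$, let $S_\alpha$ be the block row $(T_{\alpha\beta})_{\beta\in[n]^r}$, and let $\phi$ be a $\C^{Nn^r}$-valued polynomial of degree at most $\ell$. The commutation relations $[\partial_i,\partial_j^*]=\delta_{ij}$ give
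\[
\Big\|\sum_\alpha S_\alpha\partial_\alpha^*\phi\Big\|_2^2
=\sum_{j=0}^qj!\binom qj^2\sum_{\gamma\in[n]^j}\ \sum_{\alpha,\alpha'\in[n]^{q-j}}
\langle S_{\gamma\alpha}\partial_{\alpha'}\phi,\,S_{\gamma\alpha'}\partial_\alpha\phi\rangle .
\]
For $j<q$, put $Z_{\gamma ist}=\sum_\alpha(S_{\gamma\alpha})_{is}\overline{\partial_\alpha\phi_t}$. The sum over $\gamma,\alpha,\alpha'$ equals $\E\sum\overline{Z_{\gamma ist}}Z_{\gamma its}$. Its modulus is at most
\[
\E\sum|Z_{\gamma ist}|^2\le v_0^2\sum_\alpha\|\partial_\alpha\phi\|_2^2\le v_0^2\,\ell^{q-j}\|\phi\|_2^2 .
\]
Consequently,
\begin{equation}\label{iso}
\Big\|\sum_\alpha S_\alpha\partial_\alpha^*\phi\Big\|_2^2=q!\,\|T^{q,r}\phi\|_2^2+O_{m,\ell}(v_0^2)\|\phi\|_2^2 .
\end{equation}
Take $\phi=(\partial_\beta\psi)_{\beta\in[n]^r}$ for a unit vector $\psi\in\cP_\ell$. Then
\[
\|B_{q,r}\psi\|_2\le\sqrt{q!}\,\|T^{q,r}\phi\|_2+C_{m,\ell}v_0 .
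\]
The adjoint of the map $\psi\mapsto T^{q,r}\phi$ is the operator in \eqref{iso} with $q$ and $r$ exchanged. So $\|T^{q,r}\phi\|_2\le\sqrt{r!}\,\|T^{q,r}\|+C_{m,\ell}v_0$, and \eqref{Bqr} follows.

\medskip
(iii) Here $m!\sum_\alpha T_\alpha^2=I$, so $\kappa_0=\kappa_m=1$, and (ii) gives $\limsup\E\|Y\|\le2$. Fix $j\ge1$ and a unit vector $y\in\C^N$, and put $\psi=\sum_{i=0}^jB_{m,0}^iy$. The summands have different Hermite degrees, and by \eqref{iso} their norms tend to $1$. By \eqref{Bqr}, the terms of $Y$ with $0<q<m$ are $o(1)$ on $\cP_{jm}$. Hence $\|\psi\|_2^2\to j+1$ and $\langle\psi,Y\psi\rangle\to2j$. By \eqref{easy}, $\liminf\E\|Y\|\ge2j/(j+1)$. Let $j\to\infty$ and use \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sym}]
The inclusion $\operatorname{supp}\mu\subset S$ follows from (c) and Corollary \ref{gap}, since $S$ is closed. Let $x\notin\operatorname{supp}\mu$. Choose $f\in C_c^\infty$, with $0\le f\le1$, that equals $1$ near $x$ and vanishes on $\operatorname{supp}\mu$. Put $F=f(Y_N)$. By (c), $N^{-1}\E\|F\|_F^2\to0$.

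Fix $q,r$, and let $H=\E\nabla^{q,r}F$. By (a) and the orthogonal invariance of $g$,
\[
(U_\gamma\otimes O_\gamma^{\otimes q})H=H(U_\gamma\otimes O_\gamma^{\otimes r}).
\]
So the top eigenspace of $H^*H$ is invariant. By (b) and Lemma \ref{gauss}(iv),
\[
\|H\|^2\le\frac{\|H\|_F^2}{\rho_rN}\le\frac{(q+r)!\,\E\|F\|_F^2}{\rho_rN}\to0 .
\]
By Lemma \ref{calc}, $\sigma(F)$ is bounded and $L^{3/2}v(F)\to0$. Thus, for every fixed $J$, condition \eqref{hyp} holds for all large $N$. Proposition \ref{random} gives $[F]\to0$. With probability tending to one there is therefore no eigenvalue in the set where $f=1$. By the converse assertion of Corollary \ref{gap}, $x\notin S$.
\end{proof}

\section{Mathematical Tools}

\begin{lemma}[\cite{BBvH,Tr}]\label{nck}
Let $A_1,\dots,A_n$ be nonrandom complex $N_1\times N_2$ matrices, and let $X=\sum_\alpha g_\alpha A_\alpha$. Put $\sigma^2=\max\{\|\sum A_\alpha^*A_\alpha\|,\|\sum A_\alpha A_\alpha^*\|\}$ and $v=\sup_{|\xi|=1}\|\sum\xi_\alpha A_\alpha\|_F$. Then
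\[
(\E\|X\|^2)^{1/2}\le C\big(\sigma+v\log^{3/2}(N_1+N_2)\big),\qquad
(\E\|X\|^4)^{1/4}\le C\sigma\log^{1/2}(N_1+N_2).
\]
\end{lemma}

For Hermitian matrices of order $d$, the bound $\E\|X\|\le2\sigma+Cv^{1/2}\sigma^{1/2}\log^{3/4}d$ is proved in \cite{BBvH}, and $\E\|X\|\le\sigma\sqrt{2\log2d}$ can be found in \cite[Chapter 4]{Tr}. Hermitian dilation gives the rectangular case. The higher moments follow from Lemma \ref{gauss}(i), since $\|X\|$ is a $\min(\sigma,v)$-Lipschitz function of $g$.

\begin{lemma}[see \cite{Pi86} for (i) and \cite{Ja} for (ii)--(v)]\label{gauss}
Let $Z$ be real-valued and locally Lipschitz. Let the other functions below take values in a finite-dimensional Hilbert space.
\begin{enumerate}
\item[(i)] $\|Z-\E Z\|_4\le C\|\,|\nabla Z|\,\|_4$. If $|\nabla Z|\le A$, then $\mathbf P(Z\le\E Z-t)\le e^{-t^2/(2A^2)}$ for $t\ge0$.
\item[(ii)] If $\psi$ is a polynomial of degree at most $\ell$, then $\|\psi\|_4\le3^{\ell/2}\|\psi\|_2$.
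\item[(iii)] If $\psi,\phi_1,\dots,\phi_n$ are polynomials of degree at most $\ell$, then
\[
\sum_\alpha\|\partial_\alpha\psi\|_2^2\le\ell\|\psi\|_2^2,\qquad
\Big\|\sum_\alpha\partial_\alpha^*\phi_\alpha\Big\|_2^2\le(\ell+1)\sum_\alpha\|\phi_\alpha\|_2^2 .
\]
\item[(iv)] If $u\in L^2$, then $\sum_{\alpha\in[n]^k}|\E\partial_\alpha u|^2\le k!\,\E|u|^2$.
\item[(v)] If $\psi$ lies in the Hermite chaos of order $m$, then the component of $\psi(\sqrt{1-p}\,g+\sqrt p\,h)$ of Hermite degree $j$ in $h$ has squared norm $\binom mjp^j(1-p)^{m-j}\|\psi\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{calc}
Let $B(g)$ be Hermitian and locally Lipschitz. Let $f$ be real with $f'\in C_c^\infty$, and write $f'(y)=\int e^{iuy}w(u)\,du$. Then $\sigma(f(B))\le\|w\|_{L^1}\sigma(B)$ and $v(f(B))\le\|w\|_{L^1}v(B)$.
\end{lemma}

\begin{proof}
The divided-difference formula for the derivative of a matrix function gives
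\[
\partial_\alpha f(B)=\int\!\!\int_0^1e^{isuB}(\partial_\alpha B)e^{i(1-s)uB}\,ds\,w(u)\,du .
\]
The unitary factors do not depend on $\alpha$. They therefore change neither the norm of the block column $(\partial_\alpha B)_\alpha$ nor the quantity $\nu$. The triangle inequality finishes the proof.
\end{proof}

\end{document}
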